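\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Homoclinic tangles and the smooth closing lemma]{Homoclinic tangles and the smooth closing lemma for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the $C^\infty$ closing lemma for area-preserving diffeomorphisms of closed surfaces, a theorem of Cristofaro-Gardiner, Prasad and Zhang. The proof covers every genus and every isotopy class, and it uses no Floer homology, gauge theory or pseudoholomorphic curves. If the closing lemma failed, then under a suitable perturbation the regions cut out by stable and unstable manifolds would change area at integer rates, not all zero. A small region cannot sustain a nonzero integer rate, and we turn this into a contradiction.
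\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The purpose of this paper is to prove the following theorem of Cristofaro-Gardiner, Prasad and Zhang \cite[Theorem 1.1]{CGPZ} by the methods of surface dynamics.

\begin{thm}[The smooth closing lemma]\label{thm:closing}
Let $(\Sigma,\omega)$ be a closed oriented surface with an area form, and give the group $\Diff(\Sigma,\omega)$ of its smooth area-preserving diffeomorphisms the $C^\infty$ topology. If $U\subset\Sigma$ and $V\subset\Diff(\Sigma,\omega)$ are nonempty open sets, then some element of $V$ has a periodic point in $U$.
\end{thm}

The usual consequence follows.

\begin{cor}[Generic density]\label{cor:density}
The maps whose periodic points are dense in $\Sigma$ form a residual subset of $\Diff(\Sigma,\omega)$.
\end{cor}

\begin{rem}[Finite regularity]
The same statements hold in the $C^r$ topology for every $r\geq1$, because smooth maps are dense among area-preserving $C^r$ diffeomorphisms \cite{ZeSmooth}. For $r=1$ they go back to Pugh--Robinson \cite{PR}.
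\end{rem}

Asaoka--Irie \cite{AI}, building on Irie \cite{Irie}, treated Hamiltonian diffeomorphisms by means of embedded contact homology. We know of two earlier proofs of the general case. The first \cite{CGPZ} establishes a Weyl law and a non-vanishing theorem for periodic Floer homology (PFH). The second combines the spectral gap argument of Edtmair--Hutchings \cite{EH} with the existence of $U$-cyclic classes \cite{CGPPZ}. Both rest on the isomorphism between PFH and Seiberg--Witten--Floer cohomology. Here the place of the spectral invariants is taken by the areas of certain regions in $\Sigma$.

\subsection*{The area law}

Let $\Sigma$ be connected, and write $|X|$ for the area of $X\subset\Sigma$. A \textbf{saddle} of an area-preserving map is a hyperbolic periodic point. A \textbf{stable} or \textbf{unstable arc} is a compact arc in the stable or unstable manifold of a saddle. A \textbf{trellis} is a finite union of such arcs, and a \textbf{polygon} is any subset of $\Sigma$ whose frontier lies in a trellis. The polygons form a Boolean algebra.

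We argue by contradiction. Let $\cG\subset\Diff(\Sigma,\omega)$ be the residual set recalled in Theorem~\ref{thm:generic}. If Theorem~\ref{thm:closing} fails, we can arrange the following.
\begin{equation}\label{eq:hyp}\tag{$*$}
\parbox{0.85\textwidth}{$U\subset\Sigma$ is an open disk, $V\subset\Diff(\Sigma,\omega)$ is open, no element of $V$ has a periodic point in $U$, and $\phi\in V\cap\cG$.}
\end{equation}
Set $W=\bigcup_{j\in\bZ}\phi^j(U)$. We perturb $\phi$ to $\phi_t=\phi\circ h_t$, where $h_t$ is a \textbf{twist}: a flow supported in an annulus, which carries one unit of area around it per unit time (see \S\ref{subsec:twists}). If the annulus lies in $W$, then every polygon $P$ of $\phi$ continues to a polygon $P_t$ of $\phi_t$. It does so for $t$ in an interval $[-\eps,\eps]$ \emph{which does not depend on $P$}. We prove two incompatible statements about these continuations.

\begin{thm}[Non-vanishing]\label{thm:nonvan}
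Assume \eqref{eq:hyp}. There are a twist supported in $W$ and a polygon $P$ such that $\frac{d}{dt}|P_t|=\pm1$.
\end{thm}

\begin{thm}[The area law]\label{thm:area}
Assume \eqref{eq:hyp}. For every twist supported in $W$ and every polygon $P$, the area $|P_t|$ is independent of $t$.
\end{thm}

\subsection{Ideas of the proofs}

\subsubsection{Integer slopes}
A homoclinic point in $U$ would give a nearby map a periodic point in $U$. So under \eqref{eq:hyp} the twist bends the sides of a polygon, but it neither moves vertices nor creates new ones. A flux computation then gives
\[
|P_t|=|P|+t\,\nu(P),\qquad \nu(P)\in\bZ .
\]
Twisting along a small loop around one vertex of a quadrilateral $P$ gives $\nu(P)=\pm1$, and the $\lambda$-lemma provides such a loop inside $W$. On the other hand areas are nonnegative, so $\nu$ vanishes on every polygon of area less than $\eps$. If $P$ could be cut into such polygons, the proof would be over.

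\subsubsection{Pieces that cannot be cut}
In general $\nu$ concentrates on finitely many periodic continua. Such a continuum $C$ has no periodic points, so it is annular and has an irrational rotation number. The same holds for its continuation $C_t$. A second flux computation shows that the rotation number of $C_t$ has the form $(R_0+mt)/(|C|+nt)$, with $m,n\in\bZ$ and $n\neq0$. This cannot be irrational for all small $t$.

\subsubsection{Comparison with previous works}
Apart from textbook facts, we import two statements, both older than the first proof of Theorem~\ref{thm:closing}. Theorem~\ref{thm:generic} lists known generic properties, and Theorem~\ref{thm:continua} collects results of Koropecki and Franks--Le Calvez on invariant continua. The deepest input is the theorem of Le Calvez--Sambarino \cite{LCS} that generically every saddle has a homoclinic point. It gives no information on whether such points lie in a prescribed open set.

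The closest earlier work is that of Franks--Le Calvez \cite{FLC} and Xia \cite{Xia} (see also \cite{KLN}), who showed that stable and unstable manifolds are generically dense. Proposition~\ref{prop:meets} is a form of their result, reproved along their lines. As discussed in \cite{FLC,Franks}, this left the possibility that both kinds of manifold pass through $U$ without crossing there. That is the possibility we exclude.

Perturbations with flux are used to create periodic and homoclinic points in \cite{FLC,Xia,XiaHom,LCS}. Our formula for $\nu$ is an infinitesimal version of the formula of MacKay--Meiss--Percival \cite{MMP} for the area of a lobe as a difference of actions. The plan of finding a quantity which must move under perturbation, but cannot unless periodic orbits appear, is Irie's \cite{Irie}. As far as we know, the use of the integrality of $\nu$ to prove Theorem~\ref{thm:area} is new.

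The Floer-theoretic methods give more than Theorem~\ref{thm:closing}. We do not reprove the results of \cite{CGPZ} about PFH itself. Nor do we obtain the local Hamiltonian perturbations and the period bounds of \cite{EH}.

\section{Preliminaries}\label{sec:prelim}

The surface $\Sigma$ is connected except in \S\ref{sec:closing}. We use the $\lambda$-lemma and the Birkhoff--Smale theorem, by which a transverse homoclinic point is a limit of periodic points; see \cite[Chapter 6]{KH}.

\subsection{Twists and flux}\label{subsec:twists}

Let $A\subset\Sigma$ be a smooth closed annulus. Let $H$ be a smooth function on $A$, equal to $0$ near one boundary circle and to $1$ near the other. Extend $dH$ by zero to a closed one-form $\alpha$ on $\Sigma$. The flow $h_t$ of the vector field $X$ with $\omega(X,\cdot)=\alpha$ is a \textbf{twist} supported in $A$. It preserves $\omega$ and $\alpha$. Note that $\int_\gamma\alpha\in\bZ$ for any path $\gamma$ with endpoints outside $A$.

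For a smooth family of paths $\gamma_t:[0,1]\to\Sigma$ put
\[
\Flux(\gamma_t)=\int_0^1\omega(\partial_t\gamma_t,\partial_r\gamma_t)\,dr,
\]
and extend this linearly to one-chains. It is the rate at which $\gamma_t$ sweeps out area. By Stokes' theorem, the derivative of the area of a moving two-chain is the flux of its boundary. For $\phi\in\Diff(\Sigma,\omega)$ and $\phi_t=\phi\circ h_t$, the chain rule gives
\begin{equation}\label{eq:flux}
\Flux(\phi_t\gamma_t)=\Flux(\gamma_t)+\int_{\gamma_t}\alpha .
\end{equation}

\subsection{Generic area-preserving maps}

A saddle $p$ divides each of $W^s(p)$ and $W^u(p)$ into two \textbf{branches}. By a \textbf{heteroclinic point} we mean any point of $W^u(p)\cap W^s(q)$, where $p$ and $q$ are saddles. We allow $p=q$, so homoclinic points and the saddles themselves are included.

\begin{thm}\label{thm:generic}
There is a residual, hence dense, set $\cG\subset\Diff(\Sigma,\omega)$ whose elements have the following properties.
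\begin{enumerate}
\item[(G1)] There is a periodic point. Every periodic point is elliptic or a saddle, and stable and unstable manifolds meet transversally.
\item[(G2)] Every elliptic periodic point has arbitrarily small neighborhoods which are disks bounded by finitely many stable and unstable arcs.
\item[(G3)] The four branches of a saddle have the same closure.
\item[(G4)] For every saddle $p$, the set $W^u(p)\cap W^s(p)$ contains a point other than $p$.
\end{enumerate}
\end{thm}

The nondegeneracy and transversality in (G1) are due to Robinson \cite{Rob}.\footnote{The existence of a periodic point is also standard. By the Lefschetz formula it is in question only on the torus, for maps isotopic to the identity or to a power of a Dehn twist. A small translation makes the mean rotation vector, respectively the mean vertical rotation number, rational. Then \cite{CZ}, respectively the Poincar\'e--Birkhoff theorem in the form of \cite{AZ}, gives a periodic point. A further small perturbation makes it nondegenerate, hence persistent.} Property (G2) is due to Zehnder \cite{Ze} and (G3) to Mather \cite{Mather}. Property (G4) is due to Pixton \cite{Pixton} on the sphere, Oliveira \cite{Oliveira} on the torus, and Le Calvez--Sambarino \cite{LCS} in general. We need the following consequences.

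\begin{lem}\label{lem:box}
Let $p$ be a saddle of $\phi\in\cG$ and let $v\in W^u(p)\cap W^s(p)$, possibly $v=p$. For each of the four branches of $p$, suppose we are given an arc crossing it transversally. Then $v$ lies in the interior of arbitrarily small quadrilaterals whose sides lie on iterates of these arcs.
\end{lem}

\begin{proof}
Pass to a power of $\phi$ that fixes $p$ and its branches. By the $\lambda$-lemma, the forward iterates of an arc crossing a stable branch contain arcs which converge in $C^1$ to any given arc of $W^u(p)$. They do so from the side of $W^u(p)$ on which that branch leaves $p$. The two stable branches thus give approximations from both sides. In the same way, backward iterates of the other two arcs approximate $W^s(p)$ from both sides. Since $W^u(p)$ and $W^s(p)$ are transverse at $v$, four such arcs enclose $v$.
\end{proof}

\begin{prop}\label{prop:generic}
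Let $\phi\in\cG$.
\begin{enumerate}
\item[(a)] Every periodic point has arbitrarily small neighborhoods which are polygons.
\item[(b)] Every heteroclinic point lies in the closure of the set of periodic points.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By (G2) we need only consider a saddle $p$. By (G4), some unstable branch $\Gamma^u$ of $p$ crosses some stable branch $\Gamma^s$. By the $\lambda$-lemma, arcs of $\Gamma^u$ and $\Gamma^s$ form a grid in the open quadrant at $p$ between these branches. Take a rectangle of this grid with a point of $\Gamma^u$ in its interior. By (G3) every branch of $p$ enters the rectangle, and so meets its boundary. The second unstable branch is disjoint from $\Gamma^u$, so it crosses $\Gamma^s$. Likewise the second stable branch crosses $\Gamma^u$. Lemma~\ref{lem:box} now gives small quadrilaterals around $p$ with sides in $W^u(p)\cup W^s(p)$.

(b) Let $x\in W^u(p)\cap W^s(q)$. By the Birkhoff--Smale theorem we may assume $p\neq q$. Then $q$ lies in the closure of $W^u(p)$, hence by (G3) in that of $W^s(p)$. So $W^s(p)$ meets the boundary of a small quadrilateral around $q$ as in (a). Being disjoint from $W^s(q)$, it crosses $W^u(q)$. By the $\lambda$-lemma, $x$ is then a limit of transverse homoclinic points of $p$, and so of periodic points.
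\end{proof}

\subsection{Continua without periodic points}

A continuum $C\subset\Sigma$ is \textbf{annular} if it is the intersection of a sequence of closed annuli, each lying essentially in the interior of the previous one. If $N$ is one of these annuli, then $N\setminus C$ has two components, the \textbf{sides} of $C$, each containing one boundary circle. An \textbf{angle function} is a homotopy equivalence $\theta:N\to\bR/\bZ$.

\begin{thm}[Koropecki; Franks--Le Calvez]\label{thm:continua}
Let $f\in\Diff(\Sigma,\omega)$. Let $C\neq\Sigma$ be a continuum of positive area with $f(C)=C$, containing no periodic point. Then $C$ is annular and $f$ preserves its sides. For any angle function $\theta$, the map $\theta\circ f-\theta$ lifts near $C$ to a continuous real function $u$, and the \textbf{rotation number}
\[
\frac1{|C|}\int_C u\,\omega
\]
is irrational.
\end{thm}

\begin{proof}
We reduce this to the published statements. The main theorem of \cite{Kor} concerns homeomorphisms of a closed orientable surface with no wandering points. It says that an invariant continuum without periodic points is annular or is the whole surface. So $C$ is annular.

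Next, \cite[Proposition 5.2]{FLC} concerns area-preserving homeomorphisms of $\bR/\bZ\times\bR$ homotopic to the identity. It says that on an essential invariant continuum without periodic points, all invariant probability measures have the same irrational rotation number. Suppose $f$ preserves the sides of $C$, so that $u$ exists. Choose smooth annular neighborhoods $B,B'$ of $C$ with $B\cup f(B)\subset\Int B'$, and identify $B'$ with $\bR/\bZ\times[0,|B'|]$, preserving area. Since $C$ is invariant, $B'\setminus B$ and $B'\setminus f(B)$ have equal area on each side of $C$. Hence $f|_B$ extends to an area-preserving homeomorphism of the cylinder which is the identity outside $B'$, and the proposition applies.

If $f$ exchanged the sides, then $\theta\circ f+\theta$ would lift to a real function $v$. For $f^2$ we could then take $u=v\circ f-v$, whose integral over $C$ is zero. This contradicts the case just treated.
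\end{proof}

\section{The area law}\label{sec:area}

In this section we prove Theorem~\ref{thm:area}, up to one computation which is carried out in \S\ref{sec:support}. Assume \eqref{eq:hyp}, and fix a twist supported in an annulus $A\subset W$. The set $E=\Sigma\setminus W$ is compact and $\phi$-invariant, and $\phi_t=\phi$ on its neighborhood $\Sigma\setminus A$.

\subsection{Continuation of polygons}

\begin{lem}\label{lem:pinned}
There is $\eps>0$ such that, for $|t|\leq\eps$, all periodic and heteroclinic points of $\phi_t$ lie in $E$. In particular, $\phi_t$ and $\phi$ have the same periodic points.
\end{lem}

\begin{proof}
First, no $\psi\in V$ has a heteroclinic point $x\in U$. Such a point is not periodic, so it is isolated in the closure of its orbit. Compose $\psi$ with a small area-preserving rotation about $x$, supported away from the rest of this closure. This keeps the orbit and makes the intersection at $x$ transverse. A transverse intersection in $U$ persists for some nearby map in $V\cap\cG$. That map has a periodic point in $U$ by Proposition~\ref{prop:generic}(b), contrary to \eqref{eq:hyp}.

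Since $A\subset W$ is compact, we can choose $\eps$ so that, for $|t|\leq\eps$, the map $\phi_t$ lies in $V$ and every $\phi_t$-orbit which meets $A$ also meets $U$. A periodic or heteroclinic orbit of $\phi_t$ misses $U$, so it misses $A$. It is therefore an orbit of $\phi$ which misses $U$, and so it lies in $E$.
\end{proof}

From now on $|t|\leq\eps$. On the stable and unstable manifolds of $\phi$ define
\[
g_t=\phi_t^{\,i}\circ\phi^{-i}\ \text{ on unstable arcs},\qquad
g_t=\phi_t^{-i}\circ\phi^{\,i}\ \text{ on stable arcs},\qquad i\gg0 .
\]
The backward iterates of an unstable arc, and the forward iterates of a stable arc, converge to a periodic orbit and so eventually miss $A$. Hence on a given arc $g_t$ is independent of $i$ for large $i$, and its image is an unstable, respectively stable, arc of $\phi_t$. At heteroclinic points, which lie in $E$, both formulas give the identity. Clearly $g_t\circ\phi=\phi_t\circ g_t$.

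\begin{lem}\label{lem:isotopy}
For every trellis $T$ there is a smooth isotopy $G_t$ of $\Sigma$, $|t|\leq\eps$, with $G_0=\mathrm{id}$, which fixes $E$ pointwise and agrees with $g_t$ on $T$.
\end{lem}

\begin{proof}
Let $T^u$ and $T^s$ be the unions of the unstable and of the stable arcs of $T$. Fix $i$ large. Let $Y^u$ and $Y^s$ be the time-dependent vector fields generating the isotopies $\phi_t^{\,i}\circ\phi^{-i}$ and $\phi_t^{-i}\circ\phi^{\,i}$ of $\Sigma$. Both vanish on an open neighborhood $O$ of $E$. The compact sets
\[
\{(t,g_t(x)):x\in T^u\setminus O\},\qquad \{(t,g_t(x)):x\in T^s\setminus O\}
\]
are disjoint, since a common point would give a heteroclinic point of $\phi_t$ outside $O$. Let $\chi$ be a smooth function on $[-\eps,\eps]\times\Sigma$, equal to $1$ on the first set and $0$ on the second. The isotopy generated by $\chi Y^u+(1-\chi)Y^s$ has the required properties.
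\end{proof}

For a polygon $P$ with frontier in $T$, set $P_t=G_t(P)$. This does not depend on $T$ or $G_t$, because an isotopy which starts at the identity and fixes the frontier of $P$ pointwise must preserve $P$. One isotopy serves for any finite collection of polygons, so $P\mapsto P_t$ respects the Boolean operations. Moreover
\begin{equation}\label{eq:continuation}
P_t\cap E=P\cap E,\qquad (\phi(P))_t=\phi_t(P_t).
\end{equation}
The second identity holds because $\phi_t\circ G_t\circ\phi^{-1}$ agrees with $g_t$ on $\phi(T)$.

\subsection{Integrality}

Let $\gamma$ be a stable or unstable arc with endpoints in $E$. These endpoints are fixed by $g_t$, and $\alpha$ is closed. So \eqref{eq:flux} gives
\[
\Flux(g_t\phi\gamma)=\Flux(\phi_tg_t\gamma)=\Flux(g_t\gamma)+\int_\gamma\alpha .
\]
Now $g_t$ is the identity on far backward iterates of an unstable arc, and on far forward iterates of a stable arc. Therefore
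\begin{equation}\label{eq:arcflux}
\Flux(g_t\gamma)=\sum_{j<0}\int_{\phi^j\gamma}\alpha\quad(\gamma\text{ unstable}),\qquad
\Flux(g_t\gamma)=-\sum_{j\geq0}\int_{\phi^j\gamma}\alpha\quad(\gamma\text{ stable}).
\end{equation}
These are finite sums of integers, independent of $t$.

By transversality a trellis $T$ is a finite graph. We call the finitely many components of $\Sigma\setminus T$ \textbf{cells}.

\begin{prop}\label{prop:integer}
For every polygon $P$ there is an integer $\nu(P)$ with $|P_t|=|P|+t\,\nu(P)$. The function $\nu$ is finitely additive and $\phi$-invariant, and
\begin{equation}\label{eq:small}
\nu(P)\neq0\quad\Longrightarrow\quad |P|\geq\eps .
\end{equation}
\end{prop}

\begin{proof}
Up to a null set, $P$ is a union of cells of a trellis. The oriented boundary of this union is a cycle in the trellis, hence a sum of stable and unstable arcs ending at heteroclinic points. By \eqref{eq:arcflux}, the derivative of $|P_t|$ is a constant integer. Additivity is clear, and invariance follows from \eqref{eq:continuation}. Finally, \eqref{eq:small} holds because $|P_{\pm\eps}|\geq0$.
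\end{proof}

\subsection{Proof of Theorem~\ref{thm:area}}\label{subsec:proof}

Suppose that $\nu$ is not identically zero. We reach a contradiction in four steps.

\textbf{Step 1:} We decompose $\nu$ into atoms. By \eqref{eq:small}, a family of disjoint polygons with $\nu\neq0$ has at most $|\Sigma|/\eps$ members. Let $Z_1,\dots,Z_d$ be such a family with $d$ as large as possible. By maximality, $\nu$ vanishes on any polygon disjoint from all the $Z_i$. Also, whenever $Z_i$ is partitioned into finitely many polygons, exactly one of them has $\nu\neq0$. Thus
\[
\nu=\sum_i\nu(Z_i)\,\mu_i,\qquad \mu_i(P)=\frac{\nu(P\cap Z_i)}{\nu(Z_i)},
\]
where the $\mu_i$ are distinct finitely additive probability measures with values in $\{0,1\}$. Finitely many distinct measures of this kind are carried by disjoint polygons, so they are linearly independent. The decomposition is therefore unique, and $\phi$ permutes the $\mu_i$. Put $\mu=\mu_1$, $Z=Z_1$ and $n=\nu(Z)\neq0$. Choose a power $f=\phi^k$, $k\geq 1$, that preserves $\mu$, and write $f_t=\phi_t^k$.

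\textbf{Step 2:} We locate $\mu$ on a continuum. Define
\[
C=\bigcap_{\mu(P)=1}\overline P .
\]
The polygons with $\mu=1$ are closed under finite intersections. Each contains a cell with $\mu=1$, since $\mu$ vanishes on trellises by \eqref{eq:small}. So $C$ is a directed intersection of continua, and hence a continuum. It satisfies $f(C)=C$.

By Proposition~\ref{prop:generic}(a) and \eqref{eq:small}, every periodic point has a neighborhood with $\mu=0$. So $C$ contains no periodic point, and $C\neq\Sigma$ by (G1). Being compact and invariant, $C$ then meets no stable or unstable manifold. Hence $C$ lies in the interior of every polygon with $\mu=1$. Applying this to $P$ or to its complement, we find for every polygon $P\subset Z$ that
\begin{equation}\label{eq:atom}
\nu(P)=n\ \text{ if }C\subset P,\qquad \nu(P)=0\ \text{ otherwise}.
\end{equation}
By compactness, every neighborhood of $C$ contains the closure of a cell with $\mu=1$. In particular $|C|\geq\eps$, and Theorem~\ref{thm:continua} applies to $C$.

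\textbf{Step 3:} We continue $C$ in $t$. Inside any annulus around $C$, take a cell as in the last paragraph. Its frontier is a finite graph separating $C$ from both boundary circles, so it contains an essential simple closed curve on each side of $C$. These two curves bound a closed annulus which is a polygon. We call it a \textbf{collar}.

Choose a collar $N\subset Z$. Then choose collars $D^1\supset D^2\supset\cdots$ with intersection $C$, each in the interior of the previous one, such that $D^1\cup f(D^1)\subset\Int N$. The set
\[
C_t=\bigcap_jD^j_t
\]
is an annular continuum, essential in $N_t$. For each $j$ we have $f^{\pm1}(D^i)\subset D^j$ when $i$ is large, so $f_t(C_t)=C_t$ by \eqref{eq:continuation}. Also $C_t\cap E=C\cap E$, so by Lemma~\ref{lem:pinned} there is no periodic point of $f_t$ in $C_t$. By \eqref{eq:atom},
\[
|C_t|=\lim_{j\to\infty}|D^j_t|=|C|+nt .
\]
This is nonnegative for $|t|\leq\eps$, and hence positive for $|t|<\eps$.

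\textbf{Step 4:} We compute the rotation number of $C_t$. Transport an angle function on $N$ by an isotopy from Lemma~\ref{lem:isotopy}, to get angle functions $\theta_t$ on $N_t$. The map $\theta_t\circ f_t-\theta_t$ on $D^1_t$ has a real lift when $t=0$, by Theorem~\ref{thm:continua}. So it has a real lift $u_t$ which is continuous in $(t,x)$. Put
\[
R(t)=\int_{C_t}u_t\,\omega .
\]
Proposition~\ref{prop:rotation} below shows that $R(t)=R(0)+mt$ for an integer $m$. By Theorem~\ref{thm:continua},
\[
\frac{R(0)+mt}{|C|+nt}
\]
is irrational whenever $|t|<\eps$. Being continuous in $t$, it is constant. Since $n\neq0$, the constant equals $m/n$. This contradiction proves Theorem~\ref{thm:area}. \qed

\section{Non-vanishing}\label{sec:nonvan}

We continue to assume \eqref{eq:hyp}. To prove Theorem~\ref{thm:nonvan}, we first need an invariant manifold through $U$.

\begin{prop}\label{prop:meets}
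Some branch of some saddle of $\phi$ meets $U$.
\end{prop}

\begin{proof}
Suppose not. Then $W$ meets no trellis. Let $W_0$ be the component of $W$ containing $U$. Since $\phi$ preserves area, $W_0$ is periodic, say of least period $k$. Put $f=\phi^k$ and $C=\overline{W_0}$. The connected set $W_0$ is disjoint from every polygon of area less than $|U|$. So $C$ contains no periodic point, by Proposition~\ref{prop:generic}(a), and $C\neq\Sigma$. By Theorem~\ref{thm:continua}, $C$ is annular. Fix an annulus $N$ around it, a smooth angle function $\theta$, and a lift $u$ of $\theta\circ f-\theta$.

We claim that $W_0$ contains a simple closed curve which is essential in $N$. Otherwise, the union of $W_0$ with the disks in $N$ bounded by its simple closed curves is an open disk. This disk misses both sides of $C$, so it lies in $C$, and it is therefore $f$-invariant. By Poincar\'e recurrence and Brouwer's plane translation theorem it contains a fixed point of $f$, which is impossible.

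Take a twist supported in an essential annulus $A\subset W_0$. The map $f\circ h_t$ preserves $C$. It agrees with $\phi_t^k$ on $W_0$, hence on $C$. By Lemma~\ref{lem:pinned} it has no periodic point in $C$ for small $t$. Its rotation number on $C$ is
\[
\frac1{|C|}\int_C\Big(u\circ h_t+\int_0^td\theta(X)\circ h_\tau\,d\tau\Big)\omega
=\frac1{|C|}\Big(\int_Cu\,\omega+t\int_Ad\theta\wedge\alpha\Big).
\]
Since $\int_Ad\theta\wedge\alpha=\pm1$, this is rational for some small $t$, contradicting Theorem~\ref{thm:continua}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvan}]
By Proposition~\ref{prop:meets} and (G3), there is a saddle $p$ all four of whose branches meet $U$. Let $v\neq p$ be a homoclinic point of $p$. By the $\lambda$-lemma, $v$ is a vertex of arbitrarily small quadrilaterals with sides alternately in $W^u(p)$ and $W^s(p)$. The point $v$ is isolated in its orbit. So we can choose such a quadrilateral $P$ whose other three vertices are not on that orbit. Let $K$ be the closure of the union of the orbits of the four vertices. These orbits accumulate only on the orbit of $p$, so $v$ is isolated in $K$.

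The open set $U$ contains an arc transverse to each branch of $p$. By Lemma~\ref{lem:box}, there is a disk around $v$ which has its boundary in $W$ and contains no other point of $K$. Take a twist supported in a thin annulus $A\subset W$ along this boundary. Then $\alpha=dH$ for a function $H$ on all of $\Sigma$, which we may take to be $1$ at $v$ and $0$ on $K\setminus\{v\}$.

Apply \eqref{eq:arcflux} to the four sides of $P$. Each term is a difference of two values of $H$ on $K$. The only nonzero one is the term $j=0$ for the stable side ending at $v$. Hence $\nu(P)=\pm1$.
\end{proof}

\section{The closing lemma}\label{sec:closing}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
We may assume that $U$ is an open disk. If $\Sigma$ is connected and the theorem fails, then any $\phi\in V\cap\cG$ satisfies \eqref{eq:hyp}. Theorems~\ref{thm:nonvan} and~\ref{thm:area} then contradict each other.

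In general, pick $\phi\in V$. Let $\Sigma_0$ be the component containing $U$, and let $k$ be its least period under $\phi$. If $h$ is area-preserving and supported in $\Sigma_0$, then $(\phi\circ h)^k=\phi^k\circ h$ on $\Sigma_0$. By the connected case, this map has a periodic point in $U$ for suitable $h$ arbitrarily close to the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
For a nonempty open set $U$, the maps with a nondegenerate periodic point in $U$ form an open set. This set is dense by Theorem~\ref{thm:closing}, since a small rotation about a periodic point makes it nondegenerate. Now intersect over a countable base of sets $U$.
\end{proof}

\section{A supporting computation}\label{sec:support}

We return to the notation of \S\ref{subsec:proof} and prove the statement used in Step 4. The idea is to write $R(t)$, approximately and up to a constant, as the area of a two-chain to which \eqref{eq:flux} and \eqref{eq:arcflux} apply.

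\begin{prop}\label{prop:rotation}
There is an integer $m$ such that $R(t)=R(0)+mt$.
\end{prop}

\begin{proof}
Fix one of the collars $D=D^j$. Put $D'=f(D)$ and $I_t=\bigcap_{i\in\bZ}f_t^i(D_t)$. The first three steps show that $\int_{I_t}u_t\,\omega$ is affine in $t$ with integer slope. The fourth lets $j\to\infty$.

\textbf{Step 1:} The function $\theta_0$ has continuous real lifts on the open polygons
\[
L=(\Int D)\setminus D',\qquad L'=(\Int D')\setminus D .
\]
Otherwise one of them, say $L'$, contains an essential simple closed curve of $N$. This curve lies on one side of $C$, within $D'$ and beyond $D$. The part of $D'$ on that side then contains the part of $D$ on that side, and has strictly larger area. This is impossible, since $f$ maps the second part onto the first.

\textbf{Step 2:} We construct the two-chain. Each boundary circle of $D$ contains a heteroclinic point. Join two such points, one on each circle, by an embedded arc $\gamma$ through $\Int D$. Put $\gamma_t=G_t(\gamma)$, where $G_t$ is given by Lemma~\ref{lem:isotopy} for a trellis containing $\partial N\cup\partial D\cup\partial D'$. The endpoints of $\gamma_t$ lie in $E$ and do not move.

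We define two real lifts $a_t$ and $b_t$ of $\theta_t$ almost everywhere on $D_t\cup D'_t$. Let $a_t$ be a continuous lift on each of $D_t\setminus\gamma_t$ and $L'_t$. Let $b_t$ be a continuous lift on $L_t$, and define it on $D'_t\setminus f_t\gamma_t$ by
\begin{equation}\label{eq:lifts}
b_t\circ f_t=a_t+u_t\quad\text{on }D_t\setminus\gamma_t .
\end{equation}
The lifts exist for $t=0$ by Step 1, and we continue them continuously in $t$. They are bounded. Put $w_t=b_t-a_t$ on $D_t\cup D'_t$ and $w_t=0$ elsewhere.

The function $w_t$ is integer-valued, and it is locally constant in $(t,x)$ away from $\gamma_t$, $f_t\gamma_t$ and the graph $\partial D_t\cup\partial D'_t$. We regard it as a two-chain. The lift $a_t$ jumps by one across $\gamma_t$, and $b_t$ jumps in the same way across $f_t\gamma_t$. Across an edge of the graph, the jump of $w_t$ is a combination of lifts of $\theta_t$ which are continuous along the edge. (Indeed $\gamma_t$ can only cross edges inside $\Int D_t$, where $a_t$ does not contribute to the jump, and similarly for $f_t\gamma_t$ and $b_t$.) So this jump is constant along the edge and in $t$. Therefore
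\[
\partial w_t=\pm(f_t\gamma_t-\gamma_t)+g_t\beta,
\]
where $\beta$ is a fixed integer combination of stable and unstable arcs with endpoints in $E$. The flux of $f_t\gamma_t-\gamma_t$ is a constant integer, by $k$ applications of \eqref{eq:flux}. So is the flux of $g_t\beta$, by \eqref{eq:arcflux}. Hence $\int_\Sigma w_t\,\omega$ is affine in $t$ with integer slope.

\textbf{Step 3:} We show that orbits which only pass through $D_t$ contribute a constant to this integral. For $l\geq1$ consider the polygon
\[
B^l=\{x\in D\setminus D' : f(x),\dots,f^{l-1}(x)\in D,\ f^l(x)\notin D\}.
\]
By \eqref{eq:continuation}, its continuation $B^l_t$ is given by the same formula for $f_t$ and $D_t$. By Poincar\'e recurrence, almost every point of $D_t\setminus I_t$ leaves $D_t$ in both forward and backward time. So, up to a null set, $D_t\cup D'_t$ is the disjoint union of $I_t$ and the sets $f_t^i(B^l_t)$ with $l\geq1$ and $0\leq i\leq l$. Since $I_t$ is invariant, \eqref{eq:lifts} gives $\int_{I_t}w_t\,\omega=\int_{I_t}u_t\,\omega$. Thus
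\begin{equation}\label{eq:passages}
\int_\Sigma w_t\,\omega=\int_{I_t}u_t\,\omega+\sum_{l\geq1}\int_{B^l_t}\Big(\sum_{i=0}^lw_t\circ f_t^i\Big)\omega .
\end{equation}
By \eqref{eq:lifts} the inner sum telescopes. For almost every $x\in B^l_t$ it equals
\[
b_t(x)+\sum_{i=0}^{l-1}u_t(f_t^ix)-a_t(f_t^lx).
\]
If $x\in\Int B^l_t$, then $x\in L_t$ and $f_t^lx\in L'_t$. So on $\Int B^l_t$ this expression is continuous in $(t,x)$, and it is an integer. For each of the finitely many components $P$ of $\Int B^l$, it therefore takes a single value on $P_t$, independent of $t$. Now $P$ is a polygon in $Z$ disjoint from $C$, so $|P_t|$ is constant by \eqref{eq:atom}. Hence the sum over $l$ in \eqref{eq:passages} is independent of $t$. By Step 2, $\int_{I_t}u_t\,\omega$ is affine in $t$ with an integer slope $m_j$.

\textbf{Step 4:} We have $C_t\subset I_t\subset D^j_t$, and the bounded function $u_t$ does not depend on $j$. So for each $t$ the integral $\int_{I_t}u_t\,\omega$ tends to $R(t)$ as $j\to\infty$. Thus $m_jt\to R(t)-R(0)$ for every $t$. The integers $m_j$ therefore converge to an integer $m$, which has the required property.
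\end{proof}

\end{document}
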